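\documentclass{amsart}
\usepackage{amsmath,amssymb,eucal}
\usepackage[OT2,OT1]{fontenc}
\DeclareMathAlphabet{\cyr}{OT2}{wncyr}{m}{n}
\newcommand{\Sha}{\cyr{X}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rhob}{\bar\rho}
\newcommand{\RG}{R\Gamma}
\newcommand{\Rps}{R^{\mathrm{ps}}}
\newcommand{\Rfl}{R^{\mathrm{fl}}}
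\newcommand{\Rloc}{R_{\mathrm{loc}}}
\newcommand{\power}[2]{#1[\![ #2 ]\!]}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tam}{Tam}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[The Bloch-Kato conjecture for symmetric squares]{The Bloch-Kato
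conjecture for the symmetric square of a semistable elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Bloch-Kato conjecture, at all primes, for the adjoint motive
of a semistable elliptic curve over $\QQ$ with no rational point of order
two. For an arbitrary semistable curve we prove it at all odd primes,
including the Eisenstein primes and the primes of bad reduction.
\end{abstract}

\maketitle

\section{Introduction}

F.~Diamond, M.~Flach and L.~Guo \cite{dfg}, building on
\cite{flach92,wiles,tw}, proved the $p$-part of the Bloch-Kato conjecture
for the symmetric square of an elliptic curve $E/\QQ$ of conductor $N$,
for all $p$ outside a finite set $P_E$. This set consists of the divisors
of $2N$ and the $p$ for which $E[p]$ is not absolutely irreducible over
the quadratic subfield of $\QQ(\mu_p)$. M.~Papanikolas and
N.~Ramachandran \cite[\S5]{pr} rewrote the result in terms of extensions
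of $E$ by itself. In this paper we treat the primes in $P_E$ when $E$ is
semistable.

Let $\phi:X_0(N)\to E$ be a modular parametrization, with Manin constant
$c_E$, and put $d_E=\deg\phi/c_E^2$. Let $A=\ad^0h_1(E)$, so that
$L(A,s)=L(\Sym^2E,s+1)$. Let $W$ be the module of trace zero endomorphisms
of the total Tate module of $E$. The conjecture \cite{bk,fpr} for $L(A,0)$
amounts to the formula
\begin{equation}\label{E:BK}
d_E=\frac{\#\Sha(W)}
{\#H^0(\QQ,W\otimes\QQ/\ZZ)\cdot\#H^0(\QQ,W^*(1)\otimes\QQ/\ZZ)}
\prod_{v\le\infty}\Tam_v(W),
\end{equation}
where the Tamagawa numbers are normalized by a N\'eron differential. Up to
$2$-primary parts, $W\otimes\QQ/\ZZ$ is $\Ext^1_{\Qbar}(E,E)$ and the first
group in the denominator is $\Ext^1_\QQ(E,E)$ \cite[\S5]{pr}. We will work
with the equivalent statement about determinants recalled in
\S\ref{S:pre}.

\begin{theorem}\label{T:main}
Let $E$ be a semistable elliptic curve over $\QQ$.
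\begin{enumerate}
\item[(a)] The $p$-part of the Bloch-Kato conjecture for
$L(A,0)=L(\Sym^2E,1)$ holds for every odd prime $p$.
\item[(b)] If $E(\QQ)[2]=0$, the $2$-part holds too. Thus the conjecture
holds in full for $E$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C:two}
For semistable $E$, the Bloch-Kato conjecture for $L(\Sym^2E,2)$, and hence
the formula of \cite[\S5]{pr} for this value, holds up to a power of $2$.
\end{corollary}

Part (b) applies to a positive proportion of all elliptic curves over
$\QQ$. We know of no curve without complex multiplication for which
\eqref{E:BK} had been proved. At Eisenstein primes N.~Dummigan
\cite{dummigan} constructed elements of $\Sha$ and gave numerical evidence.
Adjoint Selmer groups are known to be finite with no residual hypothesis
\cite{nt}, and C.~Khare and S.~Patrikis \cite{kp} have given effective
bounds for them.

At a prime of ordinary or multiplicative reduction, the proof has three
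steps:
\begin{itemize}
\item (Theorem~\ref{T:fin}) the ordinary deformation ring is finite over the
Iwasawa algebra; this is known for odd $p$, and for $p=2$ we prove it using
Taylor-Wiles primes whose Frobenius may be unipotent;
\item (Theorem~\ref{T:height1}) an analogue of \eqref{E:BK} holds at every
height one prime of the Hida family of $E$;
\item (\S\ref{S:values}) the errors in all these formulas, including
\eqref{E:BK}, are valuations of a single rational function on the family,
which must then be a unit.
\end{itemize}
In this way we never compare a deformation ring with a Hecke algebra at an
Eisenstein maximal ideal. Supersingular reduction at $2$ is handled by a
simpler version of the first two steps.

Several ideas are borrowed. Working at one-dimensional primes goes back to
C.~Skinner and A.~Wiles \cite{sw}, and congruence ideals of families to
H.~Hida \cite{hida88}. Deducing the complete intersection property from
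finiteness is due to G.~B\"ockle \cite{bockle}. In \S\ref{S:fin} we change
inertial types as in R.~Taylor's \cite{taylor}, and Lemma~\ref{L:depth} is in
the spirit of S.~Brochard's freeness criterion \cite{brochard}. For odd $p$
the freeness in Proposition~\ref{P:hida} is essentially in \cite{mw,ohta}.

\begin{remark}
(i) We do not prove the $2$-part when $E(\QQ)[2]\ne0$. The only missing
ingredient is Theorem~\ref{T:fin} in that case. (ii) Part (b) uses the
modularity theorems of two recent preprints, \cite{thorne} when $2$ is
ordinary or multiplicative and \cite{openai} when it is supersingular.
Part (a) does not depend on them.
\end{remark}

\section{Preliminaries}\label{S:pre}

\subsection*{Notation}
Fix a semistable $E$ with newform $f=\sum a_nq^n$, and a prime $p$. We call
$p$ \emph{ordinary} if the reduction at $p$ is good ordinary or
multiplicative, and then $\alpha\in\ZZ_p^\times$ denotes the unit root or
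$a_p$ respectively. Put $e_p=1-\alpha^{-2}$ for good ordinary reduction and
$e_p=1$ otherwise.

Let $\Sigma$ consist of the primes $\ell\ne p$ dividing $N$ and of one or two
primes not dividing $6Np$ whose Frobenius in $\QQ(E[2],\mu_{12})$ is a
complex conjugation. The latter are $\equiv11\pmod{12}$, so our modular
curves have no elliptic points, even in characteristic $p$. If $p=2$ we
arrange that $\prod_{\ell\in\Sigma}\ell\equiv1\pmod4$. Put
$M=\prod_{\ell\in\Sigma}\ell^2$ and $S=\Sigma\cup\{p,\infty\}$. Let $G$ be the
Galois group of the maximal extension of $\QQ$ unramified outside $S$. We
write $G_v$ and $I_v$ for decomposition and inertia groups, $c$ for complex
conjugation, and $\eps$ for the cyclotomic character.

\subsection*{The conjecture}
The line $A_B^+$ is spanned by the endomorphism $c$. The tangent space
$t_A=(\Lie E)^{\otimes2}$ has a basis $b$ given by a N\'eron differential
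$\omega$. As $c$ sends $\omega$ to $\bar\omega$, the period map sends $c$ to
$\pm\Omega b$, where $\Omega=|\int_{E(\mathbb C)}\omega\wedge\bar\omega|/2\pi$.
Rankin's method gives $L(\Sym^2E,2)=2\pi^2\Omega d_E/N$, and the functional
equation gives $L(\Sym^2E,1)=NL(\Sym^2E,2)/2\pi^2$; see \cite{watkins}. So
$L(A,0)=d_E\Omega$.

Now let $W=\End^0(T_pE)$. Let $\RG_c(W)$ be the fibre of
$\RG(G,W)\to\bigoplus_{v\in S}\RG(G_v,W)$, with ordinary cohomology at
infinity. For finite $v$ the complex $\RG_f(G_v,W_{\QQ_p})$ has the shape
$[D_v\to D_v]$, or $[D_p\to D_p\oplus t_{A,\QQ_p}]$ if $v=p$. Using the
identity of $D_v$, its determinant has the \emph{standard basis} $1$, or
$b^{-1}$ if $v=p$. At infinity the standard basis is $c$. If
$\RG_f(\QQ,W_{\QQ_p})$ is acyclic, these identify $\det\RG_c(W_{\QQ_p})$ with
$\QQ_p\,b\otimes c^{-1}$. The $p$-part of the conjecture \cite{fpr,bf} asserts
this acyclicity and the equality
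\begin{equation}\label{E:det}
\det\RG_c(W)=\ZZ_p\cdot d_E^{-1}\,b\otimes c^{-1}.
\end{equation}

\subsection*{Selmer complexes}
Let $\cO$ be a discrete valuation ring with valuation $v$ and fraction field
$K$ of characteristic zero. It will be $\ZZ_p$ or a localization of a domain
$\II$ finite over $\power{\ZZ_p}{y}$. In the second case, cohomology is defined
by localizing that of a finitely generated $\II$-lattice. For a complex with
cohomology of finite length, put $\chi=\sum(-1)^i\length H^i$. Its determinant
is then the fractional ideal of valuation $-\chi$.

Let $T$ be a free $\cO$-module of rank two with an odd action of $G$, and put
$W=\End^0(T)$ and $D=W\otimes K/\cO$. Maps $U_v\to\RG(G_v,W)$ for $v\in S$
define a Selmer complex $C(T)$, with a triangle
\begin{equation}\label{E:tri}
\RG_c(W)\to C(T)\to\textstyle\bigoplus_{v\in S}U_v.
\end{equation}
We always take $U_\ell=\RG(G_\ell,W)$ for $\ell\in\Sigma$, and
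\[
U_\infty=\bigl[\,W\xrightarrow{X\mapsto X-cXc}W
\xrightarrow{X\mapsto\tr(Xc)}\cO\,\bigr]
\]
in degrees $0,1,2$. Since $X+cXc=\tr(Xc)c$, the map $a\mapsto ac$ in degree
two makes $U_\infty$ a subcomplex of the periodic complex computing
$\RG(G_\infty,W)$. Over $K$, the first differential is multiplication by $2$
on the plane where $c$ acts by $-1$, and $\tr(c^2)=2$. Hence, for every
lattice,
\begin{equation}\label{E:inf}
\det U_\infty=2c\,\cO.
\end{equation}

Suppose $T$ has a $G_p$-stable summand $T^+$ of rank one with unramified
quotient. Let $W^0\subset W$ be the stabilizer of $T^+$, and let
$W^+=\Hom(T/T^+,T^+)$, so $W^0/W^+=\cO$. The \emph{ordinary condition} $U_p$
is the homotopy fibre product of $\RG(G_p,W^0)$ and $\RG(G_p/I_p,\cO)$ over
$\RG(G_p,\cO)$. There is a triangle
\begin{equation}\label{E:Up}
\RG(G_p,W^+)\to U_p\to\RG(G_p/I_p,\cO).
\end{equation}

\begin{lemma}\label{L:sel}
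Suppose that the reduction of $T$ has only scalar endomorphisms. Let $U_p$
be perfect of rank $-1$, with no cohomology above degree two, and suppose
that the cone of $U_p\otimes K/\cO\to\RG(G_p,D)$ has no cohomology in degrees
$\le0$. Let $\Sel\subset H^1(G,D)$ consist of the classes whose restriction
to $G_p$ lies in $H^1(U_p\otimes K/\cO)$. If $\Sel$ has finite length, so does
the cohomology of $C(T)$, and
\[
\chi(C(T))+v(2)=\length\Sel.
\]
\end{lemma}

\begin{proof}
By Poitou-Tate duality $H^i_c(W)=0$ for $i>3$, and $H^3_c(W)=W(-1)_G$ is a
quotient of $H^2(G_\ell,W)=W(-1)_{G_\ell}$ for $\ell\in\Sigma$. So $C=C(T)$ has
no cohomology above degree two. The complex $C\otimes K/\cO$ has no negative
cohomology, its $H^0$ is $H^0(G,D)$, and its $H^1$ is $\Sel$. The group
$H^0(G,D)$ consists of the scalars of trace zero, so it has length $v(2)$.
Thus $C\otimes K$ has cohomology only in degree two. It has rank zero by
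\eqref{E:tri}, so it is acyclic, and $H^{i+1}(C)=H^i(C\otimes K/\cO)$.
\end{proof}

The ordinary condition satisfies these hypotheses when $I_p$ acts
nontrivially on the reduction of $T^+$, for then
$H^0(G_p,(W/W^0)\otimes K/\cO)=0$.

\subsection*{Modularity and vanishing theorems}

\begin{theorem}[(a) Thorne {\cite[Thm.~D]{thorne}}; (b) OpenAI \cite{openai};
(c) Newton-Thorne {\cite[Thm.~5.4]{nt}}; (d) Tate \cite{tate76}]\label{T:known}
Let $\rho:G\to\GL_2(\Qbar_p)$ be continuous, odd and irreducible.
\begin{enumerate}
\item[(a)] If $\rho|_{G_p}$ is ordinary and potentially crystalline with
Hodge-Tate weights $\{0,1\}$, then $\rho$ is modular.
\item[(b)] If $p=2$ and $\rho|_{G_2}$ is de Rham with distinct weights, then
$\rho$ is modular up to Tate twist.
\item[(c)] If $\rho$ comes from a newform of weight two, without complex
multiplication by a subfield of $\QQ(\mu_{p^\infty})$, then
$H^1_f(\QQ,\ad^0\rho)=0$.
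\item[(d)] If $\psi$ is an even character of $G$ of finite order, then
$H^i(G,\eps^2\psi)=0$ for all $i$.
\end{enumerate}
\end{theorem}

In (d), $H^2$ vanishes because $K_2$ of a ring of $S$-integers is finite, and
$H^1$ then vanishes by the Euler characteristic formula. For odd $p$ we apply
(a) only to lifts of $E[p]^{\mathrm{ss}}$, where it is contained in
\cite{wiles,tw,sw}.

\section{Finiteness of deformation rings}\label{S:fin}

Let $\mu$ be the torsion subgroup of $\ZZ_p^\times$, and put
$\Lambda=\power{\ZZ_p}{\ZZ_p^\times/\mu}=\power{\ZZ_p}{y}$, with augmentation
ideal $(y)$. Let $\kappa:G\to\Lambda^\times$ send an arithmetic Frobenius at
$\ell$ to $\ell\langle\ell\rangle$.

Suppose $p$ is ordinary. Let $\Rps$ be the complete noetherian
$\Lambda$-algebra classifying pseudorepresentations (in Chenevier's sense)
which lift that of $E[p]$ and have determinant $\kappa$. For an $\Rps$-algebra
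$B$, let $\fX(B)$ be the set of pairs $(\rho,L)$, where
$\rho:\power{\Rps}{G}\to M_2(B)$ induces the universal pseudorepresentation
and $L\subset B^2$ is a $G_p$-stable line with unramified quotient. By
\cite[\S3]{we}, $\fX$ is a scheme of finite type over $\Rps$, and its completed
local rings at points with finite residue field are the corresponding framed
deformation rings.

Suppose instead that $p=2$ is supersingular, so that $E[2]|_{G_2}$ is
absolutely irreducible. Let $\Rfl$ classify the deformations of $E[2]$ which
are flat at $2$ and have determinant $\eps$. The flat local deformations are
connected and unipotent, so Fontaine-Laffaille theory applies to them
\cite{fl,conrad}. Their modules have a basis $e_1,e_2$, unique up to a common
scalar, with
\begin{equation}\label{E:FL}
\Fil^1=\langle e_1\rangle,\qquad\varphi^1e_1=e_2,\qquad\varphi e_2=-ue_1+ae_2 .
\end{equation}
Fixing the determinant fixes $u$. So the local deformation ring is a power
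series ring in one variable, which is generated by $a$.

\begin{theorem}\label{T:fin}
Suppose $p$ is odd or $E(\QQ)[2]=0$. If $p$ is ordinary, then
$\fX\to\Spec\Rps$ factors through a closed subscheme finite over $\Lambda$.
If $p=2$ is supersingular, then $\Rfl$ is finite over $\ZZ_2$.
\end{theorem}

Say that a ring has \emph{virtual dimension} $n$ over a base if it is a power
series ring in $m+n$ variables modulo $m$ relations, for some $m$.

\begin{proposition}\label{P:pres}
The completed local ring of $\fX$ at a point with finite residue field $k$ has
virtual dimension $3$ over the unramified extension of $\Lambda$ with residue
field $k$. The ring $\Rfl$ has virtual dimension $0$ over $\ZZ_2$.
\end{proposition}

\begin{proof}
The lifting ring at infinity is the space of matrices of trace $0$ and
determinant $-1$, of virtual dimension $2$. The lifting ring at $p$ has virtual
dimension $4$. In the flat case this follows from \eqref{E:FL}. In the ordinary
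case the line and the unramified character contribute one each, and the
off-diagonal cocycle contributes $\dim Z^1-\dim H^2=2$.

Adjoin $\PGL_2$-framings at $p$ and $\infty$, that is, six variables, to the
global lifting ring. It becomes an algebra over the two local rings. By the
usual obstruction theory (cf.\ \cite[\S4]{kw}), the relative tangent and
obstruction spaces are $H^1$ and $H^2$ of the fibre of
\[
C^{\ge1}(G,\mathfrak{sl}_2)\to\bigoplus_{v=p,\infty}
\bigl[\mathfrak{pgl}_2\to C^1(G_v,\mathfrak{sl}_2)\to
C^2(G_v,\mathfrak{sl}_2)\to\cdots\bigr].
\]
As in Lemma~\ref{L:sel}, this has no other cohomology, because $\Sigma$ is not
empty. Its Euler characteristic is $-3$, since those of $\RG_c$ and
$\RG(G_\ell,-)$ vanish. The global lifting ring therefore has virtual dimension
$3+2+4-6=3$. For $\Rfl$, remove the three framing variables.
\end{proof}

The next lemma replaces patching. It needs no bound on the size of the
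modules. This matters, because level raising at our auxiliary primes is not
under control.

\begin{lemma}\label{L:depth}
Let $\bR$ be a complete noetherian local ring of dimension at most $d$ with
irreducible spectrum, and let $\fp$ be a non-maximal prime. For $n\ge1$ let
$M_n$ be an $\bR$-module and let $J_n=(y_{1,n},\dots,y_{d,n})\subset\fp$.
Suppose that for each $j$ the natural map
\[
(M_n/J_nM_n)[Y_1,\dots,Y_d]_j\to J_n^jM_n/J_n^{j+1}M_n
\]
is bijective for all large $n$. Then $M_n=\fp M_n$ for all large $n$.
\end{lemma}

\begin{proof}
The ring $\bR'=\prod_n\bR$ acts on $M'=\prod M_n/\bigoplus M_n$. The elements
$y_i=(y_{i,n})_n$ lie in $\fp\bR'$ and form an $M'$-quasi-regular sequence. So
they form a regular sequence on the $(y_1,\dots,y_d)$-adic completion
$\widehat M$ of $M'$ \cite[Thm.~8.5.1]{bh}, unless $\widehat M=0$. Hence
$H^i_\fp(\widehat M)=0$ for $i<d$. By the Hartshorne-Lichtenbaum theorem
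\cite[Thm.~3.1]{hartshorne}, the functor $H^i_\fp$ is zero for $i\ge d$. Thus
\[
\bR/\fp\otimes^L\widehat M=\bR/\fp\otimes^L\RG_\fp(\widehat M)=0.
\]
So $M'/\fp M'=\widehat M/\fp\widehat M=0$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:fin}]
It is enough to prove finiteness modulo the maximal ideal of $\Lambda$ or of
$\ZZ_2$. Let $p$ be odd. If $E[p]$ is irreducible, it is surjective by Serre's
theorem on semistable curves, and the ring of ordinary deformations with
determinant $\eps$ is finite over $\ZZ_p$ by \cite[Thm.~3.3]{wiles} and
\cite{tw}. Otherwise $E[p]^{\mathrm{ss}}=1\oplus\bar\eps$. By
\cite[Thm.~5.1.2]{pan}, which refines \cite{sw}, the ring of pseudodeformations
with determinant $\eps$ that are reducible on $G_p$ is finite over the Iwasawa
algebra recording the restriction to $I_p$ of the character lifting $1$. The
claim follows in both cases.

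Now let $p=2$, with $\rhob=E[2]$ irreducible. By Tate's theorem \cite{tate94},
$\rhob$ is ramified at some odd prime, and inertia there acts through an
involution. So $\rhob$ is onto $\GL_2(\FF_2)$. In the ordinary case the image
of $\fX$ is then closed, as the lines $L$ form a projective scheme. If the
theorem fails, there is a non-constant deformation
$\rho_t:G\to\mathrm{SL}_2(\power{k}{t})$ of $\rhob$, with $k$ finite, which is
flat at $2$ or has an unramified quotient of rank one there. Let $\fo$ be the
ring of Witt vectors of $k$.

\emph{Local rings.} Let $\nu$ be the product of the quadratic characters modulo
the primes $\ell\in\Sigma$, multiplied in the ordinary case by the even
quadratic character of conductor $8$. It is even. Define reduced quotients
$R_v$ of the local lifting rings over $\fo$ by the following conditions. At
$\infty$, the element $c$ has characteristic polynomial $X^2-1$. At
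$\ell\in\Sigma$, a generator $\tau$ of tame inertia has characteristic
polynomial $X^2-1$. At $2$, the determinant is $\eps\nu$, and the lift is flat,
respectively lies in the image of the scheme of lifts with a stable line and
unramified quotient. Since $-1=1$ in $k$, the representation $\rho_t$
satisfies all these conditions. (At $\ell$, the eigenvalues of $\rho_t(\tau)$
are roots of unity congruent to $1$.)

We claim that $R_\infty$, $R_\ell$, $R_2$ are $\fo$-flat and geometrically
irreducible, of relative dimension at most $2$, $4$, $4$. The arguments below
apply over any finite extension of $\fo$. The ring $R_\infty$ is a normal
quadric, and the flat case follows from \eqref{E:FL}. In the other cases we
show that no component lies in the special fibre and that the rigid generic
fibre is smooth and connected.

At $\ell$, a lift is a pair $(\tau,\sigma)$ of commuting matrices, $\sigma$
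being the image of Frobenius. Commutation is the vanishing of the minors of a
$2\times3$ matrix, so every component has dimension at least $1+2+4-2=5$. The
special fibre has dimension $4$, and the generic fibre is smooth of dimension
$4$. By the choice of $\Sigma$, the group $\rhob(G_\ell)$ has order at most
two. There are three cases.
\begin{itemize}
\item If $\bar\tau\ne1$, then $\sigma$ is a linear combination of $1$ and
$\tau$, and $R_\ell$ is a power series ring.
\item If $\bar\tau=\bar\sigma=1$, scaling $\sigma-1$ connects every point to
the locus $\sigma=1$, which is the generic fibre of a normal quadric.
\item If $\bar\tau=1\ne\bar\sigma$, let $u,u'$ be the eigenvalues of $\sigma$
on the lines where $\tau=1,-1$. Then $\tau=1+2(\sigma-u)/(u-u')$. The generic
fibre is the product of a polydisc with the region $|u-1|<1$,
$|2|<|u-u'|<1$, which is connected.
\end{itemize}

At an ordinary $2$, the scheme of lifts with a line is projective over the
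lifting ring, with closed fibre a point or $\mathbb P^1$. So it suffices to
treat its completed local rings. Let $1+s$ be the value at Frobenius of the
unramified character, and let $\theta$ be the ratio of the two diagonal
characters. The maximal pro-$2$ quotient of $G_2$ has three generators and one
relation. Hence $\theta$-cocycles are the solutions of one linear equation in
three unknowns, whose coefficients generate the annihilator of
$H^2(G_2,\theta)$. By duality this ideal of $\power{\fo}{s}$ is generated by
the $\theta(g)-\eps(g)$. It is $(2,s^2)$, because $\nu$ is ramified at $2$. So
the local ring is a power series ring in two variables over
\[
\power{\fo}{s,b_1-b_1^0,b_2-b_2^0}/(s^2b_1+2b_2),
\]
where $b_1^0,b_2^0$ are Teichm\"uller representatives. This is flat with smooth
generic fibre. If $b_2^0=0$, scaling $s$ connects every point to the disc
$s=0$. If $b_2^0\ne0$, use the coordinates $s,b_2$. Then $b_2$ runs over a
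disc, while $s$ runs over the annulus $|2|<|s^2|<1$ if $b_1^0=0$, and over the
disc $|s/s_0-1|<1$, with $s_0^2=-2b_2^0/b_1^0$, if $b_1^0\ne0$. The claim
follows.

By \cite[Lemma~3.3]{blght}, $\Rloc=\widehat\bigotimes_{v\in S}R_v$ has
irreducible spectrum. Its dimension is at most $4\#S-1$.

\emph{Auxiliary primes.} Let $L$ be the maximal pro-$2$ extension of $\QQ$
unramified outside $\{2,\infty\}$, and let $G_L\subset G$ be its group. The
normal subgroup $\rhob(G_L)$ contains an involution, so it is $\GL_2(\FF_2)$.
Put $\ad=M_2(\FF_2)$. The kernel of $H^1(G,\ad)\to H^1(G_L,\ad)$ is then
$\Hom(\Gal(L/\QQ),\FF_2)$, of dimension two.

Let $\gamma$ be a cocycle whose class is outside this kernel. Since $\ad$ is a
projective $\GL_2(\FF_2)$-module, $\gamma(g')\ne0$ for some
$g'\in G_L\cap\ker\rhob$. The elements $\ne1$ of $\GL_2(\FF_2)$ span $\ad$.
So we can choose $g\in G_L$ with $\rhob(g)\ne1$ and
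$\tr(\gamma(g')\rhob(g))\ne0$. The form $X\mapsto\tr(X\rhob(g))$ kills
$(g-1)\ad$, and $\gamma(g'g)=\gamma(g')+\gamma(g)$. Hence $\gamma$ is
nontrivial on the closed subgroup generated by $g$ or by $g'g$.

Put $r=\dim H^1(G,\ad)$. By Chebotarev's theorem, for each $n$ there is a set
$Q_n$ of $r$ primes $q\notin S$, split in $\QQ(\mu_{2^{n+1}},2^{1/2^n})$ and
with $\rhob(\Frob_q)\ne1$, such that the classes in $H^1(G,\ad)$ trivial at
$Q_n$ form a space of dimension two. For $q\in Q_n$ we have
$\dim H^0(G_q,\ad)=2$ and $\dim H^1(G_q,\ad)=4$.

Let $R_{Q_n}$ classify the deformations of $\rhob$ unramified outside
$S\cup Q_n$, with framings at the places of $S$ satisfying the conditions
above. There is no condition at $Q_n$ and none on the global determinant. There
are $4\#S-1$ framing variables. By Wiles's formula for the ratio of a Selmer
group to its dual, $R_{Q_n}$ is generated over $\Rloc$ by
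\[
2-\dim H^0(G,\ad(1))+\sum_{q\in Q_n}(4-2)=2r+1
\]
elements. So it is a quotient of $\bR=\power{\Rloc}{x_1,\dots,x_{2r+1}}$, which
has irreducible spectrum of dimension at most $d=4\#S+2r$.

Choose the $x_i$ to map to elements of $R_\emptyset$ which do not depend on
$n$. Then $\rho_t$, with trivial framings, defines a map
$\bR\to R_{Q_n}\to\power{k}{t}$ which does not depend on $n$. Its kernel $\fp$
is a non-maximal prime. The following $d$ elements of $R_{Q_n}$ lift to $\fp$:
the number $2$, the framing variables, and $\tr(\tau_q-1)$ and
$\det(\tau_q-1)$ for $q\in Q_n$, where $\tau_q$ generates tame inertia. Call
the lifts $y_{i,n}$.

\emph{Modules.} Let $\Delta=\prod_{q\in Q_n}(\ZZ/q)^\times\otimes\ZZ/2^n$. The
classes of $-1$ and $2$ in $\Delta$ are trivial. Let $N'$ be the product of the
primes in $\Sigma\cup Q_n$, multiplied by $8$ in the ordinary case. Consider
$H^1(Y_0(N'),\fo[\Delta](\nu))$, localized at the non-Eisenstein ideal of
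$\rhob$; in the ordinary case take its ordinary part. This module $H_n$ is free
over $\fo[\Delta]$, since the localized cohomology with coefficients in $k$ is
concentrated in degree one. It is nonzero, since $f$ contributes to that
cohomology.

Its Hecke algebra, generated by the operators prime to $2N'$, is reduced and
$\fo$-flat and carries a deformation of $\rhob$. This satisfies our local
conditions by local-global compatibility. Twist it by the universal character of
a second copy of $\Delta$. That character is trivial on $G_2$ and $G_\infty$
and unramified at $\Sigma$, so the conditions are preserved. After adjoining
the framing variables to $H_n\otimes\fo[\Delta]$, we obtain a nonzero finitely
generated $R_{Q_n}$-module $M_n$.

The eigenvalues $1+s_q,1+s_q'$ of the elements $\tau_q$ form a basis of
$\Delta\times\Delta$, and $H_n\otimes\fo[\Delta]$ is free over
$\fo[\Delta\times\Delta]$. Moreover $\power{\fo}{s_q,s_q'}$ is free over
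$\power{\fo}{s_q+s_q',s_qs_q'}$, and $(1+s)^{2^n}-1$ tends to zero with
growing $n$. So the $M_n$ and $y_{i,n}$ satisfy the hypothesis of
Lemma~\ref{L:depth}. Its conclusion contradicts Nakayama's lemma.
\end{proof}

\section{Modular parametrizations and Hida families}\label{S:hida}

Let $M'=Mp$ if $p$ is ordinary and $M'=M$ otherwise. On homology we let Hecke
operators act covariantly. They are self-adjoint for the \emph{twisted pairing}
$(x,wx')$, where $w$ is the Fricke involution and $(\,,)$ is the intersection
pairing. Let $B_m:X_0(M')\to X_0(N)$ be induced by $z\mapsto mz$, and multiply
these symbols by multiplying their indices. Define
$\pi:H_1(X_0(M'),\ZZ_p)\to T_pE$ as the composite of $\phi_*$ with
\[
\prod_{\ell\in\Sigma}\bigl(B_1-a_\ell\ell^{-1}B_\ell+\ell^{-1}B_{\ell^2}\bigr)
\cdot\bigl(B_1-\alpha^{-1}B_p\bigr).
\]
Here $B_{\ell^2}$ is omitted if $\ell\mid N$, and the last factor is present
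only for good ordinary $p$. Then $\pi^*\omega=c_Ef^\natural\,dq/q$. The
normalized eigenform $f^\natural$ is killed by the Hecke operators at $\Sigma$,
and in the ordinary case it has eigenvalue $\alpha$ at $p$. Let $\fm$ be its
maximal ideal in the Hecke algebra. Put
\[
d^\natural=d_E\,e_p\prod_{\ell\in\Sigma}L_\ell(A,1)^{-1}.
\]

\begin{lemma}\label{L:degree}
On the $f^\natural$-eigenspace of $H_1(X_0(M'),\QQ_p)$, the twisted pairing is a
$p$-adic unit times $(c_E^2d^\natural)^{-1}(\pi x,\pi x')_E$.
\end{lemma}

\begin{proof}
The eigenspace is the image of $w\pi^\vee$, so we must show that $\pi w\pi^\vee$
is a unit times $c_E^2d^\natural$. Since $wB_m^*=B^*_{M'/Nm}w_N$, it is
$\pm\deg\phi$ times a product of local factors. For a prime $\ell\nmid N$ with
$\ell^2\|M'$, the local factor of $B_{\ell^i*}B_{\ell^j}^*$ on $f$ is
$\ell(\ell+1)$, $\ell a_\ell$ or $a_\ell^2-\ell-1$, for $|i-j|=0,1,2$. For
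$\ell\mid N$ in $\Sigma$ it is $\ell$ or $a_\ell$, and at a good ordinary $p$ it
is $p+1$ or $a_p$. Summing, the three kinds of local factor are
\[
\ell^{-2}(\ell-1)\bigl((\ell+1)^2-a_\ell^2\bigr),\qquad
-a_\ell(1-\ell^{-2}),\qquad\alpha(1-\alpha^{-2})(1-p\alpha^{-2}).
\]
Up to units, the first two are $L_\ell(A,1)^{-1}$ and the third is $e_p$.
\end{proof}

For the rest of this section and in the next, $p$ is ordinary. We write $U$ for
the Hecke operator at $p$. Let $Y_r\subset X_r$ be the modular curves for the
subgroup of $\Gamma_0(Mp^r)$ with diagonal entries in $\mu$ modulo $p^r$. So
$X_1=X_0(Mp)$, and $Y_r\to Y_0(Mp^r)$ is \'etale with group
$\Gamma_r=(\ZZ/p^r)^\times/\mu$. Put
\[
H_r=H_1(Y_r,\ZZ_p)_\fm,\qquad H=\varprojlim H_r,\qquad
H^c=\varprojlim H_1(X_r,\ZZ_p)_\fm .
\]
Let $\TT_r$ and $\TT$ be the Hecke algebras, including diamond operators, acting
faithfully on $H_r$ and $H$.

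At level $\ell^2$ with trivial character, the Hecke operator at $\ell$ has the
eigenvalue $0$ exactly once on each old space, and its other eigenvalues are
units. Ordinary stabilizations are also unique. So the forms of weight two
localized at $\fm$ have a basis of eigenforms, distinguished by their
eigenvalues outside $S$. Hence $\TT_r$ and $\TT$ are reduced, and the operators
at $\Sigma$ vanish in them.

We use the models of $Y_r$ given by a point of order $p^r$. Then
$H_r\otimes\Qbar_p$ is a sum over these eigenforms. A cusp form contributes its
Galois representation, which has determinant $\kappa$ and an unramified quotient
at $p$ on which Frobenius acts by $U$. An Eisenstein series has characters
$\eta,\eta^{-1}\kappa$ with $\eta$ unramified at $p$, and it contributes
$\eta^{-1}\kappa$. In particular we get a map $\Rps\to\TT$. Let $H^+\subset H$
and $H_r^+\subset H_r$ be the submodules on which $I_p$ acts by $\kappa$. The
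quotients by them are unramified at $p$.

\begin{proposition}\label{P:hida}
\begin{enumerate}
\item[(a)] The $\Lambda$-modules $H$ and $H^c$ are finite free, and their
quotients at level $r$ are $H_r$ and $H_1(X_r,\ZZ_p)_\fm$. There is a perfect
$\Lambda$-bilinear pairing on $H^c$ for which $\TT$ is self-adjoint and $G$ acts
with multiplier $\kappa$. Modulo $y$ it is $(x,wUx')$.
\item[(b)] The module $H^+$ is free over $\TT$ on one generator $h$, and
$\TT/y\TT=\TT_1$.
\item[(c)] The image of $h$ under $\pi$ generates $c_E(T_pE)^+$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) This is Hida's theory \cite{hida86,ohta}; we recall why $p=2,3$ are
allowed. On $H_0(Y_r,\ZZ_p)$ the operator $U$ is $p$. So the Hochschild-Serre
spectral sequence shows that $H_r$ is free over $\ZZ_p[\Gamma_r]$. It also gives
the control statement, because a power of $U$ lowers the level at $p$. By
duality the localized homology of $X_r$ relative to the cusps is free as well.

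The operator $U$ is topologically nilpotent on the span of the cusps with
denominator divisible by $p$. Indeed, it raises the power of $p$ in the
denominator, and once that power is $p^r$ the $p$ image cusps coincide. The
group $\Gamma_r$ permutes the other cusps freely. So the localized module of
cusps is free, and hence so is $H_1(X_r,\ZZ_p)_\fm$. Control for this quotient
of $H_r$ follows, as it holds after inverting $p$.

The pairings $\sum_{\gamma\in\Gamma_r}(x,wU^r\gamma^{-1}x')[\gamma]$ are perfect.
They are compatible because the correspondence $B_p^*B_{1*}$ on $X_{r+1}$
through $X_r$ is $U$ times the sum of the elements of
$\ker(\Gamma_{r+1}\to\Gamma_r)$. The multiplier is computed as in
\cite[\S4]{ohta}.

(b), (c) We begin at level one, using the $q$-expansion principle as Mazur and
Wiles do \cite[Ch.~2]{wiles}. Work over the Witt ring $\breve\ZZ_p$ of
$\overline\FF_p$. Let $\cX_1$ be the regular semistable model of $X_1$, and let
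$\cJ$ be the identity component of its Picard scheme with modulus the cusps.
This is a semi-abelian scheme with Tate module $H_1(Y_1,\ZZ_p)$. Hecke operators
and degeneracy maps extend to it \cite[Prop.~I.2.7]{fc}. Its Lie algebra is dual
to $\cM=H^0(\cX_1,\omega_{\cX_1}(\mathrm{cusps}))$.

The Tate module of a connected $p$-divisible group has no unramified quotient,
and inertia acts unipotently on $T_p\cJ$ modulo the Tate module of the formal
group. So the $\fm$-part of the formal group of $\cJ$ has Tate module $H_1^+$
and is of multiplicative type. Therefore, functorially,
\begin{equation}\label{E:lie}
(\Lie\cJ)_\fm=H_1^+(-1)\otimes\breve\ZZ_p .
\end{equation}

Suppose $g\in\cM$ vanishes modulo $p$ on the component through $\infty$. Then so
does $Ug$, by its $q$-expansion. The form $w_pg$ vanishes on the other
component. So does $Ug+w_pg$, which is pulled back from $X_0(M)$ by a map
inseparable on that component. Thus $Ug\in p\cM$. It follows that $\cM_\fm/p$
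embeds in $\power{\overline\FF_p}{q}$. Constant terms vanish, because the
operators at $\Sigma$ are zero. Comparing ranks, $(g,t)\mapsto a_1(tg)$ is a
perfect pairing of $\cM_\fm$ with $\TT_1\otimes\breve\ZZ_p$. By \eqref{E:lie},
$H_1^+$ is free over $\TT_1$ on one generator $h_1$. Since
$a_1(\pi^*\omega)=c_E$, the same identification for $E$ shows that $\pi h_1$
generates $c_E(T_pE)^+$.

Next we lift $h_1$. Let $Y_r^\mu$ be the model of $Y_r$ given by embeddings of
$\mu_{p^r}$. It extends to a smooth curve over $\breve\ZZ_p$ whose special fibre
$Z_r$ is an Igusa curve, finite \'etale over $Z_1$. This smooth curve is open in
the normalization $\cX_r$ of $\cX_1$ in $Y_r^\mu$, and $\cX_r\to\cX_1$ is finite
flat. Extension by zero and proper base change give maps
\[
H^1_c(Z_r,\ZZ_p)\to H^1_c(Y^\mu_{r,\Qbar_p},\ZZ_p)^{I_p},
\]
compatible with the traces to level one. The two models differ by the diamond
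character. So twisting by $\kappa$ and localizing gives maps
$H^1_c(Z_r,\ZZ_p)\to H_r^+$.

For $r=1$ this map is onto. Indeed, $H^1_c(Z_1,\ZZ_p)=\Hom(\mu_{p^\infty},\cJ')$,
where $\cJ'$ is the generalized Jacobian of $Z_1$ with reduced modulus. The map
comes from the homomorphism $\cJ'\to\cJ_{\overline\FF_p}$ which extends a line
bundle trivially over the other component. On Lie algebras this is dual to
restriction of differentials to $Z_1$. So it is onto $(\Lie\cJ)_\fm/p$ by the
injectivity proved above, and \eqref{E:lie} gives the assertion.

The trace $H^1_c(Z_r,\ZZ_p)\to H^1_c(Z_1,\ZZ_p)$ is onto as well, because $H^2_c$
of a $p$-torsion sheaf on a curve over $\overline\FF_p$ is zero. So $h_1$ lifts
to every $H_r^+$, and by compactness it lifts to some $h\in H^+$.

As $H/H^+$ is torsion-free over $\Lambda$, the map $H^+/yH^+\to H_1^+$ is
injective. It is therefore bijective, and $H^+=\TT h$. If $th=0$, then $tH$ is
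$G$-stable and unramified at $p$. Every constituent of $H_r\otimes\Qbar_p$ is
ramified at $p$, so $t=0$.
\end{proof}

By (b), $\TT$ is \'etale over $\Lambda$ at the points of $\TT_1[1/p]$. Each
component of $\Spec\TT$ contains such a point. So on each component $H$ is
generically either irreducible of rank two (a \emph{cuspidal} component) or a
character $\eta^{-1}\kappa$ (an \emph{Eisenstein} component).

\section{Congruence ideals at height one primes}\label{S:height}

Let $\II$ be the normalization of the component of $\Spec\TT$ through
$f^\natural$. Let $K=\Frac\II$, and let $P_f$ be the height one prime of $\II$
given by $f^\natural$. Regard $V=H\otimes_\TT K$ as a summand of
$H^c\otimes\Frac\Lambda$. The pairing on $V$ is the trace of a $K$-bilinear
pairing $[\,,]$. Writing $h$ also for its image in $V$, define
\[
\bn\in\Hom_K(V/V^+,V^+),\qquad\bn(x)=[h,x]\,h .
\]
For a stable lattice $T$, define $\delta(T)$ up to a unit by
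$W^+=\cO\cdot\delta(T)\bn$. This plays the part of a congruence number. The
definition also makes sense after specializing at $P_f$, where $\pi$ identifies
the representation with $T_pE\otimes\QQ_p$. Lemma~\ref{L:degree} and
Proposition~\ref{P:hida}(c) give
\begin{equation}\label{E:delta}
\delta(T_pE)=d^\natural\quad\text{up to a $p$-adic unit.}
\end{equation}

\begin{theorem}\label{T:height1}
Suppose $p$ is odd or $E(\QQ)[2]=0$. For every height one prime $P$ of $\II$
there is a stable $\II_P$-lattice $T\subset V$ such that $C(T)$, formed with the
ordinary condition, has cohomology of finite length and
\[
\chi(C(T))+v_P(2)=v_P(\delta(T)).
\]
\end{theorem}

Fix $P$, and use the same letter for the primes below it in $\TT$, $\Rps$ and
$\Lambda$. Hats will denote completed localizations at $P$. The reduction
$\kappa_P$ of $\kappa$ is odd in characteristic zero and of infinite order in
characteristic $p$. It factors through $\Gal(\QQ(\mu_{p^\infty})/\QQ)$, so we may
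fix $\sigma\in I_p$ with $\kappa_P(\sigma)\ne1$.

\begin{lemma}\label{L:red}
Suppose the pseudorepresentation at $P$ is reducible. Then $P$ has residue
characteristic zero, and the pseudorepresentation is $1\oplus\kappa_P$. Moreover
$\dim H^1(G,\kappa_P)=1$ and $H^2(G,\kappa_P)=0$.
\end{lemma}

\begin{proof}
For $\ell\in\Sigma$ the eigenvalues of $I_\ell$ on $V$ are roots of unity which
become $1$ at $P_f$. So $I_\ell$ acts unipotently. One of the two characters at
$P$ is unramified at $p$, hence unramified everywhere, hence trivial. Now $E[p]$
is reducible, so $p\le7$ by Mazur's theorem, and $N$ has a prime factor
$\ell\ne p$.

The monodromy at $\ell$ is nonzero on $T_pE$, hence on $V$. So the eigenvalues of
Frobenius at $\ell$ have ratio $\ell$, and $\kappa_P(\Frob_\ell)=\ell^{\pm1}$. This
is impossible in characteristic $p$. In characteristic zero it gives
$\kappa_P=\eps^{\pm1}\psi$ with $\psi$ even of finite order. With the upper sign,
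$P$ would come from a cusp form of weight two by Proposition~\ref{P:hida}(a), and
would be irreducible. So $\kappa_P=\eps^{-1}\psi$. The local groups
$H^2(G_v,\kappa_P)$ vanish, so $H^2(G,\kappa_P)$ is dual to a subspace of
$H^1(G,\eps^2\psi^{-1})$. This is zero by Theorem~\ref{T:known}(d). The Euler
characteristic formula gives the rest.
\end{proof}

Let $\rho_P$ be the irreducible representation at $P$, or else the unique
non-split extension of $1$ by $\kappa_P$. It has only scalar endomorphisms. Write
$\beta(g)$ and $\gamma(g)$ for the upper right and lower left entries of a
representation. In a suitable basis $e_1,e_2$ and for a suitable $g_0\in G$, the
pair formed by $\rho_P$ and its ordinary line satisfies
\begin{equation}\label{E:slice}
\rho(\sigma)=\operatorname{diag}(\kappa(\sigma),1),\qquad
L=\langle e_1\rangle,\qquad\beta(g_0)=1 .
\end{equation}
Let $\fY\subset\fX[1/(\kappa(\sigma)-1)]$ be defined by \eqref{E:slice}.
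Conjugation identifies $\PGL_2\times\fY$ with an open subscheme of $\fX$. Let $R$
be the completed local ring of $\fY$ at $\rho_P$.

\begin{proposition}\label{P:RT}
Under the hypothesis of Theorem~\ref{T:height1}, $R\cong\widehat\TT$, and this
ring is a finite flat complete intersection over $\widehat\Lambda$.
\end{proposition}

\begin{proof}
On $\fY$, the diagonal entries and the products $\beta(g)\gamma(g')$ are
expressible in terms of traces. Hence so is $\gamma$. On the fibre over
$P\in\Spec\Rps$ the entry $\beta$ is determined too: either some $\gamma(g')$ is a
unit, or Lemma~\ref{L:red} applies. So this fibre is a reduced rational point, and
$\widehat{\Rps}\to R$ is onto. The map $\widehat{\Rps}\to\widehat\TT$ is also onto,
since $U$ is a diagonal entry. By Theorem~\ref{T:fin}, $R$ is finite over the
discrete valuation ring $\widehat\Lambda$.

The residue field of $R$ is a local field, so a conjugate of $\rho_P$ is integral.
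It specializes to a point of $\fX$ with finite residue field. Apply
Proposition~\ref{P:pres} there, and localize at the one-dimensional prime given by
this conjugate. We get a quotient of a regular local ring of dimension $m+4$ by $m$
elements. Its dimension is that of $\fX$ at $\rho_P$, namely $3+\dim R\le4$. So it
is a complete intersection of dimension four. Hence $R$ is a complete intersection
of dimension one, and it is flat over $\widehat\Lambda$.

Let $\xi$ be the generic point of a component of $\fY$ through $\rho_P$. It lies
over the generic point of $\Spec\Lambda$. We show that $\xi$ maps into $\Spec\TT$
and that $\fY$ is unramified over $\Lambda$ at $\xi$.

Suppose first that $\rho_\xi$ is irreducible. The closure of its image in
$\Spec\Rps$ is finite over $\Lambda$. So the closure of $\xi$ contains infinitely
many points where $\rho$ is irreducible and $\kappa=\eps\psi$, with $\psi\ne1$ of
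finite order. Such a $\rho$ is potentially crystalline, so it comes from an ordinary
newform of weight two by Theorem~\ref{T:known}(a). It is tame at $\Sigma$, so its
conductor away from $p$ divides $M$, and it defines a point of $\Spec\TT$. By
density $\xi$ maps into $\Spec\TT$.

At one of these points, a tangent vector relative to $\Lambda$ is an ordinary
deformation with fixed determinant. It is potentially crystalline. At
$\ell\in\Sigma$ we have $H^1=H^1_f$ for $\ad^0\rho$, because the local
representation is generic. So the vector lies in $H^1_f(\QQ,\ad^0\rho)$. If an
ordinary form of weight two has complex multiplication, then $p$ splits in the
field. Thus Theorem~\ref{T:known}(c) applies, and $\fY$ is unramified at this point
and hence at $\xi$.

Suppose next that $\rho_\xi$ is reducible, so that $\gamma=0$. Its lower right
character is unramified at $p$, so it has finite order. It is trivial by
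Lemma~\ref{L:red}. The Eisenstein family $1\oplus\kappa$, with its Euler factors at
$\Sigma$ removed, lies in $\Spec\TT$. The lower left entry of a tangent vector at
$\xi$ is a class in $H^1(G,\kappa^{-1})$ trivial on $G_p$. By semicontinuity such
classes vanish if they vanish for $\kappa=\eps$. There they are locally trivial
everywhere, and so vanish by duality and Theorem~\ref{T:known}(d). The deformation
is therefore triangular. Its diagonal is constant, since a deformation of the
trivial character unramified at $p$ is trivial in characteristic zero. As
$H^1(G,\kappa)$ has rank one, the deformation is trivial.

So $R$ is generically reduced, hence reduced, and it is a quotient of $\widehat\TT$.
Conversely, the normalization of each component of $\Spec\widehat\TT$ carries an
ordinary lift of $\rho_P$. This is clear if $\rho_P$ is irreducible. Otherwise it
follows on cuspidal components from Ribet's lemma and the uniqueness of $\rho_P$. On
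the only Eisenstein component, which is $1\oplus\kappa$, it follows from
$H^2(G,\kappa_P)=0$. These lifts can be normalized as in \eqref{E:slice}. Since
$\widehat\TT$ is reduced, $\widehat\TT\to R$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:height1}]
Let $\fd\in R$ be a Jacobian determinant of $R$ over $\widehat\Lambda$. It generates
the Fitting ideal of $\Omega_{R/\widehat\Lambda}$. By a theorem of Tate
\cite[Appendix]{mr}, $\fd^{-1}R$ is the dual of $R$ under the trace form.

Let $\fe\subset R$ be the ideal of the Eisenstein component, with $\fe=R$ if there is
none. It is generated by the $\gamma(g)$. Indeed, modulo these the lower right
character is trivial, so all traces lie in the image of $\widehat\Lambda$.

By the description of $H$ at the end of \S\ref{S:hida}, there is an equivariant
embedding of $\widehat H$ in $(Re_1\oplus Re_2)\otimes\Frac\widehat\Lambda$ with
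$h\mapsto e_1$. Decomposing under $\sigma$ and using Proposition~\ref{P:hida}(b), we
get $\widehat H=Re_1\oplus Je_2$, where $J$ is zero on the Eisenstein component.
Stability under $g_0$ gives $J\subset R$, so $J\subset\fe$. Stability under $G$ gives
$\gamma(g)\in J$. Hence $J=\fe$, and
\[
\widehat{H^c}=R^ce_1\oplus\fe\,e_2,
\]
where $R^c$ is the cuspidal quotient of $R$.

Both summands are isotropic, as one sees by applying $\sigma$, and the pairing is
perfect. So $[e_1,e_2]\fe$ is the dual of $R^c$ under the trace form. That dual is
$\fd^{-1}\fe$. As $\fe$ is a faithful $R^c$-module, $\fd[e_1,e_2]$ is a unit in the
normalization of $R^c$.

Let $\cO=\II_P$, and let $T\subset V$ be the lattice whose completion has basis
$e_1,e_2$. Since $\bn(e_2)=[e_1,e_2]e_1$, we have $v_P(\delta(T))=v_P(\fd)$. On the
other hand, the group $\Sel$ of Lemma~\ref{L:sel} classifies the ordinary
deformations of $T$ with determinant $\kappa$ to the square-zero extension
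$\cO\oplus K/\cO$. (Conjugating by $W$ or by $\End(T)$ gives the same equivalence
relation, because $K/\cO$ is $2$-divisible.) So
$\Sel=\Hom_R(\Omega_{R/\widehat\Lambda},K/\cO)$, which has length $v_P(\fd)$. Now
apply Lemma~\ref{L:sel}.
\end{proof}

\section{Special values of $L$-functions}\label{S:values}

Take $\cO=\ZZ_p$ and $T=T_pE$. For ordinary $p$ we use the ordinary condition. For
supersingular $p=2$ we take $U_2=H^1_f(G_2,W)[-1]$, where $H^1_f$ includes the
torsion of $H^1$.

\begin{proposition}\label{P:local}
Let $p$ be ordinary or equal to $2$. The $p$-part of the conjecture holds if and only
if $C(T_pE)$ has finite cohomology and
\begin{equation}\label{E:goal}
\chi(C(T_pE))+v_p(2)=v_p(d^\natural).
\end{equation}
\end{proposition}

\begin{proof}
We will see that $U_v\otimes\QQ_p\cong\RG_f(G_v,W_{\QQ_p})$ for all $v\in S$, so that
$C(T)\otimes\QQ_p\cong\RG_f(\QQ,W_{\QQ_p})$. Suppose $\det U_v$ is spanned by $u_v$
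times the standard basis. By \eqref{E:tri}, the equality \eqref{E:det} says that
\[
v_p(d_E)=\chi(C(T))+\sum_{v\in S}v_p(u_v).
\]
We have $u_\infty=2$ by \eqref{E:inf}. It remains to show that, up to units,
$u_\ell=L_\ell(A,1)$ and $u_p=e_p^{-1}$.

For $\ell\in\Sigma$, the complex $U_\ell$ is the fibre of $1-\Frob$ on the perfect
complex $\RG(I_\ell,W)$. So the identity of that complex gives a basis of
$\det U_\ell$. Rationally, the part coming from $H^0(I_\ell,-)$ is $\RG_f$. The part
coming from $H^1(I_\ell,-)$ lies in degrees $1$ and $2$. It is acyclic, and its
differential has determinant $L_\ell(A,1)^{-1}$ up to a unit. This gives $u_\ell$.

Let $p$ be ordinary. Then $W^+$ is the Tate module of an unramified twist
$\mathcal G$ of the formal multiplicative group, and $\Lie\mathcal G=\ZZ_pb$. The
logarithm identifies $\det\mathcal G(p\ZZ_p)$ with $p\ZZ_pb$; for $p=2$ this takes the
torsion into account. The operator $1-\varphi$ on $D_{\mathrm{cris}}(W^+_{\QQ_p})$ has
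valuation $-1$. So the determinant of $\mathcal G(p\ZZ_p)[-1]$ is spanned by the
standard basis $b^{-1}$ of $\det\RG_f(G_p,W^+_{\QQ_p})$.

For good ordinary reduction, $H^1(G_p,W^+)=\mathcal G(p\ZZ_p)$ and
$H^2(G_p,W^+)\cong\ZZ_p/e_p$. The functor $\RG_f$ is exact on crystalline
representations. On $W^0/W^+$ it gives $\RG(G_p/I_p,-)$. On $W/W^0$ it is acyclic,
with differential the unit $1-p\alpha^{-2}$. By \eqref{E:Up} we obtain the required
isomorphism and $u_p=e_p^{-1}$.

For multiplicative reduction, $W^+=\ZZ_p(1)$, and $W^+_{\QQ_p}$ and $W_{\QQ_p}$ have
the same $\RG_f$. The class $\mathbf q$ of the extension $W^0$ is the square of the
Tate parameter or its inverse. By \eqref{E:Up}, $H^0(U_p)=0$, the group $H^1(U_p)$ is
the $p$-adic completion of $\QQ_p^\times/\mathbf q^{\ZZ}$, and
$H^2(U_p)\cong\ZZ_p/v_p(\mathbf q)$. The quotient of $H^1(U_p)$ by
$\mathcal G(p\ZZ_p)$ is also $\ZZ_p/v_p(\mathbf q)$. These two finite groups cancel,
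and $u_p=1$.

Finally let $p=2$ be supersingular, and let $\mathcal D$ be the Fontaine-Laffaille
module of $E$. The complex $1-\varphi:\Fil^0\End\mathcal D\to\End\mathcal D$ computes
the endomorphisms and the flat self-extensions of $T$ (cf.\ \cite[\S4]{bk}). Flatness
is preserved by isogeny, so the latter form the whole of $H^1_f(G_2,\End T)$. The
trace maps this complex onto $[\ZZ_2\xrightarrow{0}\ZZ_2]$. Comparing with the
cohomology sequence of $0\to W\to\End T\to\ZZ_2\to0$, we see that $U_2$ has the same
determinant as the kernel $[\Fil^0\End^0\mathcal D\to\End^0\mathcal D]$. Since
$\End^0\mathcal D/\Fil^0=\ZZ_2b$, we get $u_2=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
\emph{Ordinary primes.} Put $W_K=\End^0(V)$, and let $\cA$ be the image of
$\power{\II}{G}$ in $\End_K(W_K)$. This is a finite $\II$-algebra, and it preserves
every stable lattice. There is a bounded complex $F^\bullet$ of finitely generated
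projective right $\cA$-modules such that $\RG_c(-)=F^\bullet\otimes_\cA-$ on finitely
generated $\cA$-modules \cite{flach00}, \cite[\S1.6]{fk}.

The Euler characteristic of $\RG_c$ of a finite module is trivial. Applying this to
the simple $\cA$-modules shows that $F^{\mathrm{even}}$ and $F^{\mathrm{odd}}$ contain
each indecomposable projective equally often. Fix an isomorphism between them. It gives
a basis of $\det\RG_c(W)$ for every stable lattice $W$, compatibly with change of
lattice and of coefficients. The same argument applies to $\RG(G_\ell,-)$ for
$\ell\in\Sigma$.

Fix also a basis of the determinant of $\RG(G_p,\II\bn)$, which is a perfect complex of
rank $-1$ over the local ring $\II$. Use the canonical basis of
$\det\RG(G_p/I_p,\II)$, and the basis $c$ at infinity. By \eqref{E:tri} and
\eqref{E:Up}, the product of all these is a basis $z$ of $\det C(V)$, where $C(V)$ is
the Selmer complex over $K$. For every $P$ and every stable $\II_P$-lattice $T$, the
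definition of $\delta$ and \eqref{E:inf} give
\begin{equation}\label{E:z}
\det C(T)=2\,\delta(T)^{-1}\,\II_P\cdot z .
\end{equation}

By Theorem~\ref{T:height1}, $C(V)$ is acyclic. So $z$ is identified with an element of
$K^\times$, and \eqref{E:z} reads
\[
-v_P(z)=\chi(C(T))+v_P(2)-v_P(\delta(T)).
\]
The same theorem shows that $v_P(z)=0$ for all $P$. As $\II$ is normal,
$z\in\II^\times$.

Now take $P=P_f$. There $\TT$ is \'etale over $\Lambda$, so $\fd$ is a unit. For the
lattice $T$ of Theorem~\ref{T:height1} it follows that $\delta(T)$ is a unit and
$\Sel=0$. Since $2$ is a unit too, the proof of Lemma~\ref{L:sel} shows that $C(T)$ is
acyclic. Reducing modulo $P_f$, we find that $C(T_pE)\otimes\QQ_p$ is acyclic, and that
the reduction of the basis $z$ is identified with the value $z(P_f)\in\ZZ_p^\times$.

The algebra $\cA$ acts on $\End^0(T_pE)$, with $\II$ acting through $\II\to\ZZ_p$. So
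the argument for \eqref{E:z} applies to this lattice as well, and gives
$\det C(T_pE)=2\,\delta(T_pE)^{-1}\ZZ_p\cdot z(P_f)$. With \eqref{E:delta}, this is
\eqref{E:goal}.

\emph{Odd supersingular primes.} Here $E[p]$ is irreducible, hence surjective. So
$p\notin P_E$, and the result is in \cite{dfg}.

\emph{The supersingular prime $2$.} By Theorem~\ref{T:fin} and
Proposition~\ref{P:pres}, $R=\Rfl$ is a finite flat complete intersection over $\ZZ_2$.
By Theorem~\ref{T:known}(b), each point of $R[1/2]$ comes from a newform of weight two
and trivial character, whose level divides $M$. As the level is odd, this form has no
complex multiplication by a subfield of $\QQ(\mu_{2^\infty})$. So $R$ is reduced by
Theorem~\ref{T:known}(c). Hence $R$ embeds in the Hecke algebra $\TT$ acting on
$H=T_2J_0(M)_\fm$, and $\TT$ is generated over $R$ by the Hecke operator at $2$.

Since $E[2]$ is absolutely irreducible, $H=T^{\mathrm{univ}}\otimes_RL$ for an
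$R$-module $L$. Passing to Fontaine-Laffaille modules gives
$(\Lie J_0(M))_\fm\cong L$. The Hecke operator at $2$ is the sum of Frobenius and
Verschiebung. It therefore acts as the element $a\in R$ of \eqref{E:FL}, and $\TT=R$.
By the $q$-expansion principle, $(\Lie J_0(M))_\fm$ is free over $\TT$ on the generator
$a_1$. So $H\cong T^{\mathrm{univ}}$; let $e_1,e_2$ be a basis.

Let $\lambda:R\to\ZZ_2$ correspond to $f^\natural$. The map $\pi$ factors through
$H\otimes_\lambda\ZZ_2\cong T_2E$, on which it is a scalar. Looking at Lie algebras,
this scalar is $c_E$ up to a unit. Write the twisted pairing as the trace of an
alternating $R[1/2]$-bilinear pairing $[\,,]$. Lemma~\ref{L:degree} shows that
$\lambda[e_1,e_2]$ is a unit times $1/d^\natural$. The twisted pairing is perfect, so
$[e_1,e_2]R=\fd^{-1}R$, where $\fd$ is a Jacobian determinant of $R$. Therefore
\[
v_2(d^\natural)=v_2(\lambda\fd)=\length(\Omega_{R/\ZZ_2}\otimes_\lambda\ZZ_2).
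\]
The local flat deformation ring is smooth. So its tangent space with coefficients in
$\QQ_2/\ZZ_2$ is divisible, and it equals $H^1_f(G_2,W)\otimes\QQ_2/\ZZ_2$. Thus the last
module is dual to $\Sel$. The hypothesis of Lemma~\ref{L:sel} on $U_2$ holds, because
$H^0(G_2,W)=0$ and $H^1/H^1_f$ is torsion-free. That lemma gives \eqref{E:goal}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:two}]
Let $p$ be odd. Given the functional equation, the $p$-parts of the conjectures for $A$
and for $A^*(1)=A(1)$ are equivalent if the local conjecture $C_{EP}$ holds for
$W_{\QQ_p}|_{G_p}$ \cite[\S III.4.5]{fpr}. It holds for crystalline representations of
$G_p$ \cite{bb}, and it is compatible with exact sequences of semistable representations
\cite[App.~C]{perrin}. The constituents of $W_{\QQ_p}|_{G_p}$ are crystalline. The
translation into $\Ext$-groups in \cite[\S5]{pr} is valid at every odd prime.
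\end{proof}

\end{document}
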